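\documentclass{siamltex}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Sharp error estimates for filtered quantities in artificial viscosity approximations of one dimensional hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Burgers' equation, filtered quantities converge with essentially first order in the viscosity $\nu$. We determine the corresponding order for strictly hyperbolic systems with data of small total variation. The filtered error is $O(\nu^{1/2})$ in general and $O(\nu^{4/5})$ if all fields are genuinely nonlinear. Both exponents are sharp, so the first order scalar theory fails for systems. For finite elements of degree $k$ with linear artificial viscosity we obtain, in the genuinely nonlinear case, a filtered error of order $h^{4k/(5k+5)}$, valid through shocks and in the inviscid limit.
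\end{abstract}

\section{Introduction}
For scalar conservation laws the basic $L^1$ error estimate has order $1/2$ \cite{Ku}. When the flux is convex, Tadmor \cite{Ta} and Nessyahu and Tadmor \cite{NT} showed that the order doubles in a negative norm; see also \cite{RSS}. Burman \cite{Bu} used their duality argument to study shock capturing finite elements for the Burgers' equation. He measured the error $e$ after applying the differential filter
\begin{equation}\label{filter}
-\delta^2\partial_{xx}\tilde e+\tilde e=e ,
\end{equation}
and obtained bounds that are uniform in the viscosity. The idea behind these works is that averages of a flow can be computed more accurately than the flow itself. We ask to what extent this holds for systems
\begin{equation}\label{sys}
\partial_tu^\nu+\partial_xf(u^\nu)=\nu\partial_{xx}u^\nu,\qquad u^\nu(0,\cdot)=u_0:\R\to\R^n .
\end{equation}

For data of small total variation, Bianchini and Bressan \cite{BB} proved that $u^\nu$ converges to a limit $u^0$. Bressan and Yang \cite{BY} obtained the $L^1$ rate $\nu^{1/2}|\log\nu|$ for genuinely nonlinear systems. The rate $\nu^{1/4}$ was proved in \cite{BHWY} when linearly degenerate fields are allowed. Better rates are known for piecewise smooth solutions with noninteracting shocks \cite{GX}. For general data we know of no weak estimate that improves on the $L^1$ bounds. The scalar proofs rely on the Oleinik inequality $\partial_xu\le C/t$. It extends to some Temple systems \cite{HJ}, but it fails in general, because interactions create new centred rarefactions \cite{BC}.

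We use the norm $\|e\|_*:=\sup_x|\int_{-\infty}^xe\,dy|$. The kernel of \eqref{filter} is $e^{-|x|/\delta}/2\delta$, so an integration by parts gives
\begin{equation}\label{fn}
\|\tilde e\|_{L^\infty}+\delta\|\partial_x\tilde e\|_{L^\infty}\le 3\delta^{-1}\|e\|_* .
\end{equation}
Our main result, Theorem \ref{main}, is the estimate
\begin{equation}\label{intro}
\|(u^\nu-u^0)(t)\|_*\le
\begin{cases}C\,\nu^{1/2}t^{1/2}&\text{for every strictly hyperbolic system},\\
C\,\nu^{4/5}t^{1/5}&\text{if all fields are genuinely nonlinear}.\end{cases}
\end{equation}
Theorem \ref{sharp} shows that neither power of $\nu$ can be improved, even if the error is only tested against one fixed smooth function. Theorem \ref{femthm} transfers \eqref{intro} to a finite element method. For genuinely nonlinear systems and degree $k\ge2$, the resulting order in $h$ exceeds $1/2$.

The exponent $4/5$ has a simple origin. Let $N$ pairs of waves of strength $1/N$ collide, at time intervals $1/N$, on one characteristic of a third family. Each collision emits a rarefaction of strength $N^{-2}$. If this rarefaction outruns diffusion before the next collision, that is, if $N^{-3}\ge(\nu/N)^{1/2}$, it adds an error of order $\nu$ to the primitive of the solution. These errors accumulate, and $N$ can be as large as $\nu^{-1/5}$.

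The proof that nothing worse can happen uses:
\begin{itemize}
\item[--] the gradient decomposition and interaction estimates of \cite{BB};
\item[--] a maximum norm estimate for the integrated linearized equation, in variables similar to Goodman's \cite{Go}, obtained along backward diffusion paths as in the adjoint method \cite{Ev};
\item[--] a bound on the waves that such a path can meet, derived from a two point identity of the kind used for the Burgers' equation in \cite{GJO};
\item[--] a local substitute for the Oleinik inequality, with a defect that is \emph{quadratic} in the transversal waves, combined with a stopping time argument.
\end{itemize}
The last item is the main new step.

Our method is semidiscrete and its artificial viscosity is of size $h^{k/(k+1)}$. We do not treat viscosities of size $h$; see \cite{Br} for the state of that problem. The example for the exponent $4/5$ has three equations, and we do not claim that this exponent is optimal for $n=2$.

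We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, where $C$ depends only on $f$ and the set $K$ below. Further dependences are indicated where they occur.

\section{Hyperbolic systems with dissipation}
Let $f$ be smooth near a compact set $K\subset\R^n$. Assume that $A=Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with dual bases of right and left eigenvectors $r_j,l_j$. The $j$th field is \emph{genuinely nonlinear} if $D\lambda_j\cdot r_j$ does not vanish. Throughout,
\begin{equation}\label{data}
u_0=u^*\in K\text{ near }-\infty,\qquad u_0\text{ is constant near }+\infty,\qquad TV(u_0)\le\eps_0 .
\end{equation}
Here $\eps_0$ is a small multiple of a constant $\eps$, which is chosen small in terms of $f$ and $K$. We set $\lambda_j^*=\lambda_j(u^*)$. We use the following two results.

\begin{proposition}[{\cite[Theorem 1 and (1.12)]{BB}}]\label{bb1}
The solutions $u^\nu$ exist globally, satisfy $TV(u^\nu(t))\le\eps$, and converge in $L^1_{loc}$ to $u^0$ as $\nu\to0$. They depend Lipschitz continuously on $u_0$ in $L^1$, uniformly in $t$ and $\nu\ge0$. Solutions of $z_t+(A(u^\nu)z)_x=\nu z_{xx}$ satisfy $\|z(t)\|_{L^1}\lesssim\|z(t')\|_{L^1}$ for $t\ge t'$.
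\end{proposition}

Now let $\nu=1$, write $u=u^1$, and put $\Q=|u_x|^2+|u_{xx}|^2+|u_{xxx}|^2$.

\begin{proposition}[{\cite[\S2 and \S\S4--10]{BB}}]\label{bb2}
There is $\hat t\sim\eps^{-2}$ such that $\|u_x\|_{L^\infty}\lesssim t^{-1/2}$ for $t\le\hat t$, and the following holds for $t\ge\hat t$. The first three space derivatives of $u$ are $O(\eps)$ in $L^1\cap L^\infty$, and
\[
u_x=\sum_jv_j\tilde r_j,\qquad u_t=\sum_j(w_j-\lambda_j^*v_j)\tilde r_j .
\]
Here $\tilde r_j=\tilde r_j(u,v_j,\sigma_j)$ is a unit vector, smooth in its arguments, with $\tilde r_j(u,0,\sigma)=r_j(u)$. The speed is $\sigma_j=\lambda_j^*-\theta(w_j/v_j)$, with $\theta$ smooth and compactly supported. The coefficients $v_j,w_j$ are $C^{1,1}$ functions of $(u,u_x,u_{xx})$ that vanish when $u_x=u_{xx}=0$. With $\tilde\lambda_j=\tilde r_j\cdot A\tilde r_j$ they solve
\begin{equation}\label{vw}
v_{j,t}+(\tilde\lambda_jv_j)_x-v_{j,xx}=\phi_j,\qquad w_{j,t}+(\tilde\lambda_jw_j)_x-w_{j,xx}=\psi_j ,
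\end{equation}
where $\phi_j,\psi_j=O(\Q)$. Finally $\int_{\hat t}^\infty\!\int\E\,dx\,dt\lesssim\eps^2$, where
\begin{multline*}
\E=\sum_j\big(|\phi_j|+|\psi_j|+|v_jw_{j,x}-w_jv_{j,x}|\big)\\
+\sum_{j\ne k}\big(|v_jv_k|+|v_jw_k|+|v_{j,x}v_k|+|v_{j,x}w_k|+|v_jw_{k,x}|\big).
\end{multline*}
\end{proposition}

We record some consequences. The quantities $v_j,w_j,v_{j,x},w_{j,x}$ are $O(\Q^{1/2})$. Since $\tilde r_j-r_j$ and $\partial_\sigma\tilde r_j$ are $O(|v_j|)$,
\begin{equation}\label{rt}
(\tilde r_j-r_j)_x=O(|v_j||u_x|+|v_{j,x}|+|w_{j,x}|).
\end{equation}
Applying $l_j$ to $u_{xx}=u_t+Au_x$ gives
\begin{equation}\label{rel}
v_{j,x}=w_j+(\lambda_j-\lambda_j^*)v_j+O(\Q).
\end{equation}
For a fixed family $i$ we define
\[
\Lambda=\sum_{j\ne i}(|v_j|+|w_j|)+\Q .
\]
Then
\begin{equation}\label{tr}
l_j\cdot u_x,\quad l_j\cdot u_t,\quad l_j\cdot u_{xx},\quad v_{j,x}\quad\text{are }O(\Lambda)\qquad(j\ne i).
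\end{equation}
Lastly, expand $u_x\cdot u_{tx}-u_t\cdot u_{xx}$ in the basis $\tilde r_j$. The diagonal terms equal $v_jw_{j,x}-w_jv_{j,x}$, and the others are bounded by the second sum in $\E$. Hence
\begin{equation}\label{wr}
|u_x\cdot u_{tx}-u_t\cdot u_{xx}|\lesssim\E .
\end{equation}

\section{Artificial viscosity finite element method}
Let $V_h\subset H^1(\R;\R^n)$ consist of the continuous piecewise polynomials of degree $k\ge1$ on a uniform mesh of size $h$. Let $I_h$ be the Lagrange interpolant and set
\[
\hat\nu=Mh^{k/(k+1)} .
\]
Let $\bar u_0$ be a standard mollification of $u_0$ at the scale $\hat\nu$. The method reads: find $u_h(t)\in I_h\bar u_0+V_h$, with $u_h(0)=I_h\bar u_0$, such that
\begin{equation}\label{fem}
(\partial_tu_h,v_h)+(\partial_xf(u_h),v_h)+\hat\nu(\partial_xu_h,\partial_xv_h)=0\qquad\text{for all }v_h\in V_h .
\end{equation}
Let $\bar u$ solve \eqref{sys} with viscosity $\hat\nu$ and data $\bar u_0$. The next lemma follows from a duality argument in the manner of Schatz \cite{Sch}. In this section constants may depend on $k$.

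\begin{lemma}\label{disc}
Given $t_*>0$, let $M$ be large enough and then $h$ small enough. Then $u_h$ exists on $[0,t_*]$, and there $\|u_h-\bar u\|_{L^2}\lesssim\hat\nu^{3/2}$ and $\|u_h-\bar u\|_{L^\infty}\lesssim1$.
\end{lemma}

\begin{proof}
Rescale $t$ and $x$ by $\hat\nu$. The viscosity becomes $1$, the mesh size $\eta=h/\hat\nu$, and the final time $T=t_*/\hat\nu\ge1$. Note that $T\eta^k=t_*M^{-k-1}$. By Proposition \ref{bb1} and parabolic regularity, each derivative of $\bar u$ is bounded in $L^1\cap L^\infty$ uniformly for $t\ge0$. Modify $f$ outside a neighbourhood of the range of $\bar u$ so that $Df$ and $D^2f$ are bounded. Then $u_h$ exists globally.

Put $e=u_h-\bar u$ and $m=k+4$. For $t_1\le T$ let $E=\sup_{t\le t_1}\|e\|_{H^{-m}}$ and $X=E+\eta^k$. Testing the error equation with $\vartheta=u_h-I_h\bar u$ gives
\[
\tfrac{d}{dt}\|\vartheta\|_{L^2}^2+\|\vartheta_x\|_{L^2}^2\lesssim\|\vartheta\|_{L^2}^2+\eta^{2k}.
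\]
Interpolating $L^2$ between $H^1$ and $H^{-m}$, we deduce
\begin{equation}\label{en}
\sup_{t\le t_1}\|e\|_{L^2}\lesssim X,\qquad\int_0^{t_1}\|e_x\|_{L^2}^2\,dt\lesssim TX^2 .
\end{equation}

Let $\varphi_t+A(\bar u)^T\varphi_x+\varphi_{xx}=0$ with $\|\varphi(t_1)\|_{H^m}=1$. Proposition \ref{bb1} and duality give $\|\varphi\|_{L^\infty}\lesssim1$, and hence $\|\varphi_x\|_{L^\infty}\lesssim1$. Each component $\varphi\cdot r_j(\bar u)$ solves a scalar backward equation with speed $\lambda_j$ and a source that is bounded in $L^1$. The energy estimates for these components, followed by those for the derivatives of $\varphi$, yield
\[
\sup_t\|\varphi_x\|_{H^{k+1}}^2+\int_0^{t_1}\|\varphi_x\|^2_{H^{k+2}}\,dt\lesssim T .
\]
Set $\chi=\varphi-I_h\varphi$ and $\Delta f=f(u_h)-f(\bar u)$. Galerkin orthogonality gives
\[
\big[(e,\varphi-\chi)\big]_0^{t_1}=\int_0^{t_1}\big\{-(e,\chi_t)+(e_x-\Delta f,\chi_x)+(\Delta f-A(\bar u)e,\varphi_x)\big\}\,dt .
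\]
Since $\|e(0)\|_{L^1}\lesssim\eta^{k+1}$, interpolation estimates and \eqref{en} lead to
\[
E\lesssim\eta^{k+1}+T\eta^kX+TX^2 .
\]
For $T\eta^k$ and $\eta$ small, continuity in $t_1$ gives $E\le\eta^k$ up to time $T$. Thus $\|e\|_{L^2}\lesssim\eta^k$, and an inverse inequality gives $\|e\|_{L^\infty}\lesssim\eta^{k-1/2}$. The modification of $f$ is therefore inactive. Since $\eta^k\le\hat\nu$, scaling back proves the lemma.
\end{proof}

\section{The linearized problem}
In this section $\nu=1$, and we move the origin of time to $\hat t$, so that Proposition \ref{bb2} holds for $t\ge0$. The constants in $\lesssim$ do not depend on $\eps$ or on time. We write $C_\eps$ for constants that may depend on $\eps$. We fix a family $i$ and put $\lambda=\lambda_i(u)$, $v=v_i$, $w=w_i$. After a Galilean change of variables we may assume $\lambda_i^*=0$.

\subsection{Estimates along backward paths}
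For a bounded drift $b$ let $D^b=\partial_t+b\partial_x-\partial_{xx}$. Let $\G^b[F]$ be the solution of $D^b\Psi=F$ with $\Psi(0)=0$. Equivalently,
\[
\G^b[F](t,x)=\mathbb E\int_0^tF(t',X_{t'})\,dt',
\]
where $X$ is the diffusion with generator $\partial_{xx}-b\partial_x$, run backward in time from $(t,x)$. The operator $\G^b$ preserves order, and
\[
|\G^b[D^bF]|\le2\sup|F|,\qquad \G^b[|F|]\le t^{1/2}\G^b[F^2]^{1/2}.
\]
We omit the superscript when $b=\lambda$, and we call $b$ \emph{admissible} if $|b-\lambda|\lesssim|u_x|$. By \eqref{tr}, for smooth $g$,
\begin{equation}\label{Dg}
D(g(u))=O(\Lambda),\qquad D(g(u)u_x)=O(\Lambda).
\end{equation}
We also use the notation
\[
\av{F}_s(t,x)=\frac1{2s}\int e^{-|\xi|/s}F(t,x+\xi)\,d\xi,\qquad
\F_s=\frac{v_x^2}{|v|+1/s}+\frac{w_x^2}{|w|+1/s}.
\]
The constant $s_0\geq1$ below depends only on the gaps between the eigenvalues. It is fixed in the proof of Lemma \ref{lin}.

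\begin{lemma}\label{paths}
Let $b$ be admissible and $s\ge1$. Then
\begin{itemize}
\item[(a)] $\G^b[\Lambda]\lesssim\eps$ and $\G^b[\F_s]\lesssim\eps\log(2+s)$;
\item[(b)] $\G[\av{\Lambda}_s]\lesssim\eps$ if $s\le s_0$, and for all $s$ if the $i$th field is genuinely nonlinear.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with a transversality principle. Suppose that $P\ge0$ satisfies $P_t+(cP)_x-P_{xx}\ge0$, and that $b-c\ge c_0>0$. Then
\begin{equation}\label{trans}
D^b\int_{-\infty}^xP\,dy\ge c_0P .
\end{equation}
If $c-b\ge c_0$, the same holds with $\int_x^\infty$. For $j\ne i$ take $c=\tilde\lambda_j$, and let $P$ have source $|\phi_j|+|\psi_j|$ and initial value $|v_j|+|w_j|$. By \eqref{vw}, $P\ge|v_j|+|w_j|$ and $\|P(t)\|_{L^1}\lesssim\eps$. Hence $\G^b[|v_j|+|w_j|]\lesssim\eps$. The same bound holds for all translates in $x$ of $v_j$ and $w_j$.

(a) We have $D^b|u-u^*|^2=-2|u_x|^2+O(\eps\Lambda)$. Moreover, for $m=1,2$,
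\begin{equation}\label{bern}
D^b|\partial_x^mu|^2\le-|\partial_x^{m+1}u|^2+C\sum_{l=1}^m|\partial_x^lu|^2 .
\end{equation}
Thus $\G^b[\Lambda]\lesssim\eps+\eps\G^b[\Lambda]$, which gives the first claim. Let $H''(v)=1/(|v|+1/s)$ with $H(0)=H'(0)=0$. By \eqref{vw}, $D^bv=O(\Q)$, so
\[
D^bH(v)=-\frac{v_x^2}{|v|+1/s}+O(\Q\log(2+s)).
\]
The same holds for $w$, and the second claim follows.

(b) A subscript $\xi$ denotes translation by $\xi$, and $\av{\cdot}=\av{\cdot}_s$ also denotes the average in $\xi$. Put $\mathcal X=\G[\av\Lambda]$. Inequality \eqref{bern} holds for translates as well, so
\[
\mathcal X\lesssim\eps+\G[\av{|u_x|^2}].
\]
For $s\le s_0$ we use
\[
D|u_\xi-u^*|^2=-2|u_{\xi,x}|^2+O\big(\eps\Lambda_\xi+\eps|u_\xi-u|^2\big)
\]
and Hardy's inequality $\av{|u_\xi-u|^2}\le4s^2\av{|u_x|^2}$. They give $\mathcal X\lesssim\eps+\eps\mathcal X$.

Now let the field be genuinely nonlinear and $s$ arbitrary. By \eqref{Dg}, the difference $d=\lambda_\xi-\lambda$ satisfies
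\[
Dd+\partial_\xi(d^2/2)=O(\Lambda_\xi+\Lambda).
\]
Multiply by $\operatorname{sgn}\xi$ and by $2d$ in turn, and average. Since $d=0$ at $\xi=0$,
\begin{align*}
D\av{d\operatorname{sgn}\xi}&=-\av{d^2}/2s+O(\av\Lambda+\Lambda),\\
D\av{d^2}&=-2\av{d_x^2}+\eps\,O\big(\av{d^2}/s+\av\Lambda+\Lambda\big).
\end{align*}
The first identity gives $\G[\av{d^2}]/s\lesssim\eps+\mathcal X$. The second then gives $\G[\av{d_x^2}]\lesssim\eps+\eps\mathcal X$. Genuine nonlinearity means that
\begin{equation}\label{gnl}
|u_x|\lesssim|\lambda_x|+\Lambda .
\end{equation}
Therefore $|u_{\xi,x}|^2\lesssim d_x^2+\Lambda+\eps\Lambda_\xi$, and again $\mathcal X\lesssim\eps+\eps\mathcal X$.
\end{proof}

\subsection{Stability in the maximum norm}
We write $D_i,\G_i$ when the family needs to be specified.

\begin{lemma}\label{lin}
Let $Z$ be a bounded solution of $Z_t+A(u)Z_x-Z_{xx}=u_x$ on $[0,T]$, with $\|Z(0)\|_{W^{1,\infty}}\le C_\eps$. Then
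\[
\sup|Z|\le C_\eps+C\max_i\,\sup\G_i[|u_x|].
\]
\end{lemma}

\begin{proof}
Let $L=1+\sup(|Z|+|Z_x|)$. Parabolic regularity gives $L\lesssim C_\eps+\sup|Z|$. In this proof we rescale each $r_j$ along its integral curves so that $l_j\cdot(Dr_j\,r_j)=0$. The components $\zeta_j=l_j\cdot Z$ satisfy
\[
D_j\zeta_j=l_j\cdot u_x+(D_jl_j)\cdot Z-2l_{j,x}\cdot Z_x=O(L|u_x|).
\]
For $j=i$ we expand $Z_x=\sum_j(\zeta_{j,x}-l_{j,x}\cdot Z)r_j$. By the normalization, $l_{i,x}\cdot r_i=O(\Lambda)$. Together with \eqref{Dg} this gives
\[
D_i\zeta_i=l_i\cdot u_x+\sum_{j\ne i}F_j\zeta_{j,x}+O(L\Lambda),\qquad F_j=-2l_{i,x}\cdot r_j .
\]

We remove the sum by a corrector. Let $\mu=\lambda_i-\lambda_j$, and let $q_j$ be the bounded solution of $\mu q_j-2q_{j,x}=F_j$. Since $D_i=D_j+\mu\partial_x$,
\[
D_i(q_j\zeta_j)=\zeta_jD_iq_j+q_jD_j\zeta_j+F_j\zeta_{j,x}.
\]
As $|\mu|$ is bounded below, $|q_j|$ is bounded by an exponential average of $|u_x|$. In particular $|q_j|\lesssim\eps$. Applying $D_i$ to the equation for $q_j$ gives
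\[
(\mu-2\partial_x)D_iq_j=D_iF_j-q_jD_i\mu+2(\mu_x-\lambda_x)q_{j,x}.
\]
By \eqref{Dg}, $|D_iq_j|+|q_j|^2\lesssim\av\Lambda_{s_0}$ for a suitable $s_0$. Consequently
\[
D_i\Big(\zeta_i-\sum_{j\ne i}q_j\zeta_j\Big)=l_i\cdot u_x+O\big(L\Lambda+L\av\Lambda_{s_0}\big).
\]
Lemma \ref{paths} yields $|\zeta_i|\lesssim C_\eps+\G_i[|u_x|]+\eps L$ for every $i$. For small $\eps$ the last term is absorbed.
\end{proof}

\subsection{A substitute for the Oleinik inequality}
From here to the end of the section, the $i$th field is genuinely nonlinear. For $s\ge1$ and $t_0\ge2s$ we measure the activity near $(t_0,x_0)$ by
\[
a_s(t_0,x_0)=\int_{t_0-2s}^{t_0}\int\chi\,\Big(\frac\Lambda s+\E\Big)\,dx\,dt,\qquad\chi=\frac1{\cosh((x-x_0)/s)} .
\]

\begin{lemma}\label{window}
If $a_s(t_0,x_0)\le\eps s^{-1/4}$, then the path from $(t_0,x_0)$ satisfies
\[
\mathbb E\int_{t_0-s/2}^{t_0}(\lambda_x)_+(t,X_t)\,dt\lesssim1 .
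\]
\end{lemma}

\begin{proof}
Since $\lambda_x$ is bounded, we may assume that $s$ is large. Write $a=a_s(t_0,x_0)$ and $Q=[t_0-s,t_0]\times[x_0-s,x_0+s]$. Let $\G^b_Q$ be the solution operator of $D^b$ in $Q$ with zero data on the parabolic boundary. For $F\ge0$ we have $\G_Q^b[F]\le\G^b[F]$.

\emph{Step 1: the transversal part of $u$ is $O(a)$ in $Q$.}
Choose $t_1\in[t_0-2s,t_0-s-1]$ with $\int\chi\Lambda(t_1)\,dx\lesssim a$. For $j\ne i$ let $m_j=|v_j|+|w_j|$. By \eqref{vw},
\[
(\chi m_j)_t+\big((\tilde\lambda_j+2\chi'/\chi)\chi m_j\big)_x-(\chi m_j)_{xx}\le C\chi(\E+m_j/s).
\]
Let $P$ solve the corresponding equation from time $t_1$, with initial value $\chi m_j$. Then $P\ge\chi m_j$ and $\|P(t)\|_{L^1}\lesssim a$. Since $|\chi'/\chi|\le1/s$, \eqref{trans} applies. For admissible $b$ it gives
\begin{equation}\label{loc}
\G^b_Q[m_j]\lesssim a .
\end{equation}
Next, by \eqref{wr},
\[
\frac d{dt}\int\chi|u_x|^2=\int\chi(u_x\cdot u_{tx}-u_t\cdot u_{xx})-\int\chi'u_x\cdot u_t=O\Big(\int\chi\big(\E+\Lambda/s\big)\Big).
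\]
So $\int\chi|u_x|^2\,dx\lesssim a$ on $[t_1,t_0]$. Energy estimates on time intervals of unit length extend this bound to $u_{xx}$ and $u_{xxx}$ for $t\ge t_0-s$. Hence
\[
\int\chi\Lambda\,dx\lesssim a\qquad\text{for }t_0-s\le t\le t_0 .
\]

Let $z=z(u)\in\R^{n-1}$ be a complete set of Riemann invariants, so that $Dz\,r_i=0$. Put $\bar z=z(u(t_0,x_0))$. By \eqref{tr}, the derivatives $z_x,z_t,z_{xx}$ are $O(\Lambda)$. Thus the oscillation of $z$ on each time slice of $Q$ is $O(a)$, and its spatial mean varies in time by $O(a)$. The embedding $W^{1,1}\subset L^\infty$ gives $|z_x|+|u_x|^2\lesssim a$ in $Q$. Therefore
\begin{equation}\label{sup}
|z-\bar z|+\sum_{j\ne i}|v_j|\lesssim a\qquad\text{in }Q .
\end{equation}

\emph{Step 2: a scalar equation with a source of size $a^2$.}
Let $\Gamma(y)$ be the integral curve of $r_i$ on which $z=\bar z$. Define a coordinate $\omega(u)$ by
\[
\omega\Big(\Gamma(y)+\sum_{j\ne i}c_jr_j(\Gamma(y))\Big)=G(y),\qquad G''=(l_i\cdot\Gamma'')\,G',\quad G'(0)=\pm1 .
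\]
On the curve, $D\omega$ is parallel to $l_i$ and $D^2\omega[r_i,r_i]=0$. Put $\ell=D\omega\,(\lambda-A)$. Then $\ell\cdot r_i=0$ everywhere, and by \eqref{sup}
\[
\ell=O(a),\qquad D^2\omega[r_i,r_i]=O(a)\qquad\text{in }Q .
\]
We choose the sign of $G'$ so that $\lambda_x=\kappa\omega_x+O(\Lambda)$, with $\kappa=\kappa(u)$ positive and bounded away from zero.

Write $u_x=\omega_x\hat r+p$, where
\[
\hat r=\frac{\tilde r_i}{D\omega\cdot\tilde r_i},\qquad p=\sum_{j\ne i}v_j\big(\tilde r_j-(D\omega\cdot\tilde r_j)\hat r\big).
\]
The identity $\omega_t+\lambda\omega_x-\omega_{xx}=\ell\cdot u_x-D^2\omega[u_x,u_x]$ becomes $D^b\omega=S$, with
\[
b=\lambda+\beta,\qquad\beta=-\ell\cdot\hat r+D^2\omega[\hat r,\omega_x\hat r+2p],\qquad S=\ell\cdot p-D^2\omega[p,p].
\]
Since $\ell\cdot\tilde r_i=\ell\cdot(\tilde r_i-r_i)$, we have $\beta=O(|u_x|)$. So $b$, extended by $\lambda$ outside $Q$, is admissible. By \eqref{sup}, $|S|\lesssim a\sum_{j\ne i}m_j$ in $Q$.

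We also need $\beta_x$. We have $p_x=O(\Lambda)$, $\hat r_x=O(\Q^{1/2})$, $\omega_{xx}=O(|v_x|+\Lambda)$ and $D^2\omega[\hat r,\hat r]=O(a+|v|)$. With \eqref{rt} this gives
\[
|\beta_x|\lesssim\Lambda+a(|v_x|+|w_x|).
\]
Now $|v_x|\le|v|+1/s+\F_s$ and $|w_x|\le|w|+1/s+\F_s$, while \eqref{rel} gives $|w|\lesssim|v|+|v_x|+\Lambda$. Since $v_x$ and $w_x$ are bounded, we conclude that
\begin{equation}\label{beta}
|\beta_x|\lesssim\Lambda+a\big(|\omega_x|+1/s+\min(\F_s,1)\big).
\end{equation}

Let $\Theta=\G^b_Q[S]$. By \eqref{loc}, $|\Theta|\lesssim a^2$. For both $b'=b$ and $b'=\lambda$,
\[
D^{b'}\Theta^2\le-\Theta_x^2+2|\Theta||S|+\beta^2\Theta^2 .
\]
Thus $\G^{b'}_Q[\Theta_x^2]\lesssim a^4$, by \eqref{loc} and Lemma \ref{paths}(a). The hypothesis on $a$ then gives
\begin{equation}\label{theta}
\G^{b'}_Q[|\Theta_x|]\lesssim s^{1/2}a^2\le\eps^2 .
\end{equation}

\emph{Step 3: a one sided bound for $g=\omega_x-\Theta_x$.}
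Since $D^b(\omega-\Theta)=0$, we have $D^bg+b_xg=0$ in $Q$. By \eqref{beta}, on the set $\{g>0\}$,
\[
D^bg+\kappa_0g^2\le Vg,\qquad V=C\big(\Lambda+|\Theta_x|+a/s+a\min(\F_s,1)\big),
\]
with a constant $\kappa_0>0$. Lemma \ref{paths}(a), \eqref{theta} and $a\log(2+s)\lesssim\eps$ give $\G_Q^b[V]\lesssim\eps$. Hence $\rho=1+2\G^b_Q[V]$ takes values in $[1,2]$ and satisfies $D^b\rho\ge V\rho$. Local parabolic gradient estimates show that $\Theta_x$ is uniformly bounded, and therefore so are $V$ and $\rho_x$. Where it is positive, $\hat g=g/\rho$ satisfies
\[
\hat g_t+(b-2\rho_x/\rho)\hat g_x-\hat g_{xx}+\kappa_0\hat g^2\le0 .
\]
The drift here is bounded. So for $C$ large the function
\[
\frac C{t-t_0+s}+\frac{Cs^3}{(s^2-(x-x_0)^2)^2}
\]
is a supersolution, and it is infinite on the parabolic boundary of $Q$. Therefore $g\lesssim1/s$ for $t\ge t_0-s/2$ and $|x-x_0|\le s/2$. In that region
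\[
(\lambda_x)_+\lesssim1/s+|\Theta_x|+\Lambda .
\]
Since $|\lambda|\lesssim\eps$, the path leaves the region before time $t_0-s/2$ with probability $O(e^{-cs})$. The lemma follows from \eqref{theta} with $b'=\lambda$ and Lemma \ref{paths}(a).
\end{proof}

\begin{proposition}\label{fifth}
For $t\le T$ and $T\ge2$ there holds $\G[|u_x|](t,x)\lesssim T^{1/5}$.
\end{proposition}

\begin{proof}
We first bound $\G[(\lambda_x)_+]$. Let $\tau$ be a power of two comparable to $T^{4/5}$. Along the path from $(t,x)$ define stopping times $t=t_0>t_1>\cdots$ as follows. If $t_m<2$ we stop. Otherwise let $s_m$ be the largest power of two $s\le\min(\tau,t_m/2)$ such that
\[
s=1\qquad\text{or}\qquad a_s(t_m,X_{t_m})\le\eps s^{-1/4},
\]
and set $t_{m+1}=t_m-s_m/2$. By Lemma \ref{window} and the strong Markov property, each step contributes $O(1)$ in conditional expectation. It remains to bound the expected number of steps.

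There are at most $2T/\tau$ steps with $s_m=\tau$. Fix $s<\tau$. At most eight steps have $s_m=s$ and $t_m<4s$. All other steps with $s_m=s$ satisfy
\[
a_{2s}(t_m,X_{t_m})>\eps(2s)^{-1/4},
\]
and their intervals $[t_m-4s,t_m]$ have bounded overlap. For $t'$ in such an interval, $|X_{t'}-X_{t_m}|\lesssim s$ with conditional probability at least $1/2$. Summing over these steps and using Lemma \ref{paths}(b),
\[
\mathbb E\sum_ma_{2s}(t_m,X_{t_m})\lesssim\G[\av\Lambda_{2s}]+\iint\E\lesssim\eps .
\]
Their expected number is therefore $O(s^{1/4})$. Summation over $s$ gives
\[
\G[(\lambda_x)_+]\lesssim T/\tau+\tau^{1/4}\lesssim T^{1/5}.
\]

For the negative part we use an entropy bound, similar to the one used for Hamilton--Jacobi equations in \cite{CD}. Let $\varrho>0$ solve $\varrho_t+(\lambda\varrho)_x=\varrho_{xx}$ with $\varrho(0)=1$. Then $\varrho=1-\partial_x\G[\lambda]$, and the gradient estimate gives $\varrho\lesssim1+t$. Since $D\log\varrho=-\lambda_x+(\varrho_x/\varrho)^2$,
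\[
\G[-\lambda_x]\le\log\varrho\lesssim\log T .
\]
Thus $\G[|\lambda_x|]\lesssim T^{1/5}$. We conclude by \eqref{gnl} and Lemma \ref{paths}(a).
\end{proof}

\section{Error estimates for filtered quantities}
We now regard $\eps$ as fixed. Let $\gamma=4/5$ if all fields are genuinely nonlinear, and $\gamma=1/2$ otherwise.

\begin{theorem}\label{main}
There are $\eps_0>0$ and $C$, depending only on $f$ and $K$, such that for all data \eqref{data}, all $0\le\nu\le\nu'$ and all $t\ge0$,
\[
\|u^{\nu'}(t)-u^\nu(t)\|_*\le C(\nu')^{\gamma}\,t^{1-\gamma}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{bb1} we may assume that $u_0$ is smooth and $\nu>0$. Then $u^\nu$ depends smoothly on $\nu$, and $Z=\partial_\nu\int_{-\infty}^x(u^\nu-u^*)\,dy$ solves
\[
Z_t+A(u^\nu)Z_x-\nu Z_{xx}=u^\nu_x,\qquad Z(0)=0 .
\]
In the variables $(t/\nu,x/\nu)$ this is the equation of Lemma \ref{lin}. Put $T=t/\nu$. For $T\le\hat t+2$, Duhamel's formula and $\|u_x\|_{L^\infty}\lesssim T^{-1/2}+1$ give $|Z|\le C_\eps T^{1/2}$ and $|Z_x|\le C_\eps$.

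For larger $T$ we apply Lemma \ref{lin}. In all cases Lemma \ref{paths}(a) gives $\G_i[|u_x|]\le T^{1/2}\G_i[\Lambda]^{1/2}\lesssim T^{1/2}$. In the genuinely nonlinear case Proposition \ref{fifth} gives $\G_i[|u_x|]\lesssim T^{1/5}$. Hence $|Z|\le C(t/\nu)^{1-\gamma}$ for all $t$ and $\nu$. Integration from $\nu$ to $\nu'$ completes the proof.
\end{proof}

\begin{theorem}\label{femthm}
Let $u_h$ solve \eqref{fem}, with $M$ and $h$ as in Lemma \ref{disc}. Let $0\le\nu\le\hat\nu$, $t\le t_*$ and $0<\delta\le1$. Then the filtered error $\tilde e$ associated with $e=(u^\nu-u_h)(t)$ satisfies
\[
\|\tilde e\|_{L^\infty}+\delta\|\partial_x\tilde e\|_{L^\infty}\le\frac C\delta\,h^{\gamma k/(k+1)},
\]
where $C$ depends only on $f,K,k,M$ and $t_*$.
\end{theorem}

\begin{proof}
Split $e=(u^\nu-u^{\hat\nu})+(u^{\hat\nu}-\bar u)+(\bar u-u_h)$. The first term is $O(\hat\nu^\gamma)$ in $\|\cdot\|_*$ by Theorem \ref{main}. The second is $O(\hat\nu)$ in $L^1$ by Proposition \ref{bb1}. To these two we apply \eqref{fn}. By Lemma \ref{disc} and the Cauchy--Schwarz inequality, the third contributes $O(\delta^{-1/2}\hat\nu^{3/2})$.
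\end{proof}

\section{$L^p$-error estimates}
For $e\in L^1\cap BV$, integration by parts gives $\|e\|_{L^2}^2\le\|e\|_*TV(e)$. We apply this to $u^\nu-u^{\nu'}$, interpolate with the $L^\infty$ bound, and use the splitting from the last proof.

\begin{corollary}
For $2\le p<\infty$ and $t\le t_*$, under the assumptions of Theorems \ref{main} and \ref{femthm} respectively,
\[
\|(u^\nu-u^0)(t)\|_{L^p}\le C\nu^{\gamma/p},\qquad\|(u^\nu-u_h)(t)\|_{L^p}\le Ch^{\gamma k/(p(k+1))}.
\]
\end{corollary}

For genuinely nonlinear systems the $L^2$ rate is thus $\nu^{2/5}$. Interpolation of the estimate in \cite{BY} gives $\nu^{1/4}|\log\nu|^{1/2}$.

\section{Comparison with the scalar theory}
We now show that the first order estimates of \cite{Ta,NT} do not extend to systems.

\begin{theorem}\label{sharp}
There are a strictly hyperbolic $2\times2$ system, with $\gamma=1/2$, and a genuinely nonlinear $3\times3$ system, with $\gamma=4/5$, with the following property. For every small $\eps>0$ there exist $t,c>0$ and $\psi\in C_c^\infty(\R)$ such that, for each small $\nu$, some datum with $TV(u_0)\le4\eps$ satisfies
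\[
\Big|\int(u^\nu-u^0)(t,x)\,\psi(x)\,dx\Big|\ge c\,\nu^\gamma .
\]
\end{theorem}

\begin{proof}
For the first system take
\[
\alpha_t=\nu\alpha_{xx},\qquad q_t+(q+\alpha^2)_x=\nu q_{xx},
\]
with data $\alpha=\eps\operatorname{sgn}x$ and $q=0$. Then $q^0=0$ and $\int(\eps^2-\alpha^2)\,dx=c_0\eps^2\sqrt{\nu t}$ with $c_0>0$. Duhamel's formula gives
\[
\int q^\nu(1,x)\psi\,dx=-c_0\eps^2\sqrt\nu\,\Big(\int_0^1\sqrt t\,\psi'(1-t)\,dt+o(1)\Big),
\]
which proves the claim for a suitable $\psi$.

The second system has unknowns $(\alpha,\beta,q)$ and flux
\[
f=\big(\alpha^2/2-\alpha,\ \ \beta-\beta^2/2,\ \ q^2/2-(\alpha-\beta)^2\big).
\]
Its eigenvalues are $\alpha-1$, $q$ and $1-\beta$. Near the origin they are distinct and genuinely nonlinear. In the rest of the proof constants may depend on $\eps$.

\emph{The data.} Let $N=\lfloor\nu^{-1/5}\rfloor$. Let $\alpha_0$ decrease from $\eps$ to $-\eps$ by $N$ jumps of size $\eps/N$, followed by one jump of size $\eps$. Place the jumps so that the inviscid shocks cross $x=0$ at the times $t_m=1+m/N$, $1\le m\le N$, and $t=3$. For small $\eps$ and $t\le4$, these shocks do not meet and stay in $|x|<4$. Take $\beta_0(x)=\alpha_0(-x)$ and $q_0=0$. Then $\beta^\nu(t,x)=\alpha^\nu(t,-x)$. Put
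\[
V^\nu(t,x)=\big(\alpha^\nu(t,-x)-\alpha^\nu(t,x)\big)^2 .
\]
We have $q^\nu=U^\nu_x$, where $U^\nu_t+(U_x^\nu)^2/2-V^\nu=\nu U^\nu_{xx}$ and $U^\nu(0)=0$. By the Cole--Hopf and Feynman--Kac formulas,
\begin{equation}\label{fk}
\Psi(t,x):=e^{-U^\nu(t,x)/2\nu}=\mathbb E\exp\Big(-\frac1{2\nu}\int_0^tV^\nu(t',B_{t'})\,dt'\Big).
\end{equation}
Here $B$ is a Brownian motion with variance $2\nu$ per unit time, run backward from $(t,x)$.

The inviscid primitive of $\alpha$ is the minimum of $N+2$ affine solutions $L_m$. The function $-2\nu\log\sum_me^{-L_m/2\nu}$ solves the viscous equation. By comparison, the viscous and inviscid primitives differ by at most $r=2\nu\log(N+2)$. Since $\alpha^\nu$ is nonincreasing, $V^\nu\le4\eps^2$ is even in $x$ and nondecreasing in $|x|$. Taking difference quotients of the primitives gives
\begin{equation}\label{V}
V^\nu(t,y)^{1/2}\ge\alpha^0(t,-y/2)-\alpha^0(t,y/2)-8r/y\qquad(y>0).
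\end{equation}

\emph{The small collisions.} Let $d=(\nu/N)^{1/2}$. For small $\nu$, \eqref{V} gives $V^\nu\ge\eps^2/4N^2$ when $|x|\ge d$ and $|t-t_m|<d/2$. A path with $|B|\ge d$ throughout this time interval collects $\int V^\nu\ge\eps^2d/4N^2\ge\eps^2\nu/4$. The standard deviation of $B$ over a time $1/2N$ is $d$, and over a time $d$ it is $o(d)$. So this event has probability bounded below, whatever the position of the path at time $t_m+1/2N$. The Markov property on the $N$ intervals $|t-t_m|<1/2N$ yields
\[
\Psi(t,\cdot)\le e^{-2c_1N}\qquad\text{for }t\ge5/2,
\]
with some $c_1>0$.

\emph{The large collision.} Let $\bar y=\min(|y|,1)$, and suppose that $\bar y\ge32r/\eps$. By \eqref{V}, $V^\nu\ge\eps^2/4$ when $|x|\ge\bar y/2$ and $3-\bar y/8\le t\le3$. A path from $(3,y)$ leaves this set during that time interval with probability at most $4e^{-\bar y/2\nu}$. Hence $\Psi(3,y)\le5e^{-2c_1N}e^{-\eps^2\bar y/64\nu}$. If instead $\bar y<32r/\eps$, then $e^{\eps^2\bar y/64\nu}\le N+2$. In both cases, for small $\nu$,
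\[
\Psi(3,y)\le e^{-c_1N}e^{-\eps^2\bar y/64\nu}.
\]
We convolve with the heat kernel and use $V^\nu\ge0$. For $|x|\le\eps^2/32$ this gives $\Psi(4,x)\le2e^{-c_1N}e^{-x^2/4\nu}$. For small $\nu$ it follows that
\[
U^\nu(4,x)\ge x^2/2+c_1N\nu\qquad(|x|\le\eps^2/32).
\]

\emph{The inviscid solution.} Keep the data fixed and use \eqref{fk} with a viscosity $\nu'\to0$. Let $\xi(t)=x(t-3)_+$. The Cameron--Martin formula and Jensen's inequality give
\[
U^{\nu'}(4,x)\le x^2/2+\mathbb E\int_0^4V^{\nu'}(t,\xi(t)+B_t)\,dt ,
\]
where now $B_4=0$. Except at finitely many times, $V^{\nu'}\to0$ uniformly near $\xi(t)$. Hence $U^0(4,x)\le x^2/2$, and
\[
(U^\nu-U^0)(4,x)\ge c_1N\nu\qquad(|x|\le\eps^2/32).
\]

Finally, \eqref{V} gives $4\eps^2-Cr\le V^\nu\le4\eps^2$ for $|x|\ge8$. Paths from $x\ge10$ reach $x=8$ with probability $O(e^{-1/4\nu})$. So for $x\ge10$ we have $U^\nu(4,x)=16\eps^2+O(r)$ and $U^0(4,x)=16\eps^2$. Let $\varphi\ge0$ be smooth, with unit integral and support in $|x|\le\eps^2/32$. Define $\psi\in C_c^\infty$ by $\psi'=\varphi(\cdot-11)-\varphi$. Then
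\[
\int(q^\nu-q^0)(4,x)\,\psi\,dx\ge c_1N\nu-Cr\ge c\,\nu^{4/5}.
\]
\end{proof}

Tested against $\psi$, the functions $u_h$ and $u^{\hat\nu}$ differ by $O(\hat\nu)$. Theorem \ref{sharp} with viscosity $\hat\nu$ therefore shows that the orders in Theorem \ref{femthm} are also sharp for the method \eqref{fem}.

\end{document}
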